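\documentclass[11pt]{article}
\usepackage[top=1in, bottom=1in, left=1.15in, right=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\ip}[1]{\langle #1 \rangle}
\renewcommand{\div}{\mathop{\rm div}\nolimits}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\pd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\e}{\varepsilon}
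\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\ze}{\zeta}

\begin{document}

\title{Finite time blowup for the viscoelastic Navier-Stokes equations with damping in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-14mm}
\begin{abstract}
We prove that the unforced viscoelastic Navier-Stokes equations with damping develop singularities from smooth compactly supported data on $\R^n\times\TT^{d-n}$, for some large $n<d$ and some small damping coefficient. The proof rests on a nonzero self-similar steady solution with an isolated singularity, an object which does not exist for the Navier-Stokes equations in any dimension $n\ge4$. Our steady solution is energy stable, and we show that any such solution leads to blowup. No computer assistance is used.
\end{abstract}

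\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The aim of this paper is to show that coupling can produce singularities in a viscous incompressible fluid system which has the scaling and the energy law of the Navier-Stokes equations (NSE).

For NSE, large forward self-similar solutions exist and are smooth \cite{JS}, while self-similar singularities are excluded. Backward self-similar solutions in $\R^3$ are trivial under natural assumptions, by Ne\v cas--R\r u\v zi\v cka--\v Sver\'ak \cite{NRS} and Tsai \cite{Tsai}. In dimensions $n\ge4$, smooth $(-1)$-homogeneous steady solutions on $\R^n\setminus\{0\}$ vanish \cite{Sverak}, and so do all steady solutions bounded by $C/|x|$ \cite{BGLWX}. These rigidity theorems use the scalar equation satisfied by the Bernoulli function.

The forward theory extends to coupled systems. For the magnetohydrodynamics (MHD) equations and the viscoelastic Navier-Stokes equations with damping (veNSD), see \cite{LLW,Lai} and the recent paper of Lai and Tsai \cite{LT}, which constructs self-similar and discretely self-similar solutions for locally $L^2$ data. The Bernoulli argument does not extend. This raises the question whether the coupling actually allows self-similar singularities, and whether smooth solutions can then break down.

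Blowup is known for an averaged version of NSE \cite{Tao}, and for NSE in $\R^3$ with a smooth external force \cite{OpenAI,LR}. Alp\"oge and Buckmaster have announced a computer-assisted proof of blowup for the unforced NSE in $\R^3$; according to \cite{GYSHA}, its numerical certificate has not yet been released. That result would also give singular solutions of the coupled systems, with the coupled field equal to zero. We are not aware of an available proof of blowup from smooth, rapidly decaying data for the unforced NSE, viscous resistive MHD or veNSD on a flat space without boundary, in any dimension.

\subsection{The viscoelastic Navier-Stokes equations with damping}

We consider a velocity $v$, a pressure $\pi$ and vector fields $f_1,\dots,f_K$ satisfying
\begin{equation}\label{veNSD}
\begin{aligned}
\pd_tv-\De v+v\cdot\nb v-\sum_{j=1}^Kf_j\cdot\nb f_j+\nb\pi&=0,\\
\pd_tf_j-\mu\De f_j+v\cdot\nb f_j-f_j\cdot\nb v&=0,\\
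\div v=\div f_j&=0,
\end{aligned}
\end{equation}
where $\mu>0$ is the damping coefficient. When $K$ equals the space dimension, this is veNSD, introduced in \cite{LLZ}, and the $f_j$ are the columns of the deformation tensor ${\bf f}$. The cases $K=0$ and $K=1$ are NSE and MHD. The system is invariant under the scaling $U(x,t)\mapsto\la U(\la x,\la^2t)$, where $U=(v,f_1,\dots,f_K)$. By a \emph{strong solution} we mean one that is continuous in time with values in every $H^m$. Strong solutions are unique and exist locally in time.

\begin{thm}\label{thm-blowup}
For every $\mu_0>0$ there are $\mu\in(0,\mu_0)$, integers $5\le n<d$, and divergence-free data $v_0,{\bf f}_0\in C^\infty_c(\R^n\times\TT^{d-n})$ such that the strong solution of the $d$-dimensional veNSD, that is \eqref{veNSD} with $K=d$, has a maximal existence time $T_*\le1$, and
\[
\limsup_{t\to T_*^-}\norm{v(t)}_{L^\infty}=\infty .
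\]
\end{thm}

\textit{Comments on Theorem \ref{thm-blowup}:}
\begin{enumerate}
\item The solution does not depend on the periodic variables and has no components in those directions. It is a finite energy solution of \eqref{veNSD} on $\R^n$ with $K=d$ columns. The torus only serves to make ${\bf f}$ a square matrix.
\item The dimensions are large and not explicit, and we obtain no blowup rate. The theorem does not cover dimension three, the value $\mu=1$ used in \cite{LT}, or MHD.
\end{enumerate}

\subsection{Singular self-similar solutions}

For $U=(v,f_j)$ and $U'=(v',f_j')$ put
\[
\sA U=(v,\mu f_j),\qquad
B(U,U')=\Big(v\cdot\nb v'-\sum_jf_j\cdot\nb f_j',\ \ v\cdot\nb f_j'-f_j\cdot\nb v'\Big).
\]
Then \eqref{veNSD} reads $\pd_tU-\sA\De U+\PP B(U,U)=0$, where the Helmholtz projection $\PP$ acts on each vector field. If $U$ is divergence free, then $\ip{B(U,U'),U'}=0$. We call a steady solution $Q$ \emph{energy stable} if
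\begin{equation}\label{stable}
|\ip{B(W,Q),W}|\le\tfrac12\ip{\sA\nb W,\nb W}\qquad\text{for all }W\in H^1(\R^n).
\end{equation}

\begin{thm}\label{thm-steady}
For every $\mu_0>0$ there are $\mu\in(0,\mu_0)$ and integers $5\le n<K$ such that \eqref{veNSD} has a nonzero, energy stable, $(-1)$-homogeneous steady solution $Q\in C^\infty(\R^n\setminus\{0\})$.
\end{thm}

\begin{thm}\label{thm-criterion}
Let $n\ge5$, $K\ge0$ and $\mu>0$. Suppose that \eqref{veNSD} has a nonzero, energy stable, $(-1)$-homogeneous steady solution $Q\in C^\infty(\R^n\setminus\{0\})$. Then there is a divergence-free $U_0\in C^\infty_c(\R^n)$ whose strong solution has maximal existence time at most $1$.
\end{thm}

\textit{Comments on Theorems \ref{thm-steady} and \ref{thm-criterion}:}
\begin{enumerate}
\item Since $n\ge5$, $Q$ belongs to $H^1_{\rm loc}(\R^n)$, solves \eqref{veNSD} across the origin, and satisfies the local energy equality. It is thus a forward self-similar solution, with data smooth away from the origin, which stays singular for all time. By \cite{Sverak}, the coupling is essential.
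\item Theorem \ref{thm-criterion} assumes neither nondegeneracy of $Q$ nor the existence of a smooth steady solution asymptotic to $Q$. It applies to MHD as well, if a suitable $Q$ can be found.
\end{enumerate}

\subsection{Strategy of the proof}

\paragraph{The steady solution.} We split $\R^n=\R^k\times\R^N$ and look for an $O(k)\times O(N)$ invariant velocity, a symmetry used for the Euler equations in \cite{KY}. The columns $f_j$ span a large representation of this group. The steady equations become an ODE system in which, as $k,N\to\infty$, the Laplacian turns into a drift. The limit system is of first order. It has three sonic points, one each for ${\bf f}$, $v$ and $\pi$, and the solution must pass smoothly through all of them. This issue is familiar from compressible implosion \cite{MRRS}. In our parameter regime, the elastic force is nearly a positive multiple of the velocity over a long range of scales. It acts as a negative friction, and a shooting argument can be started from an explicitly solvable equation. Estimates uniform in the dimension then give a solution for finite $n$.

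\paragraph{Blowup.} Blowup near a singular steady state goes back to Herrero--Vel\'azquez \cite{HV} for the semilinear heat equation. It was considered formally near Landau solutions in \cite{Gal}, and the use of Hardy's inequality for the $L^2$ stability of Landau solutions is due to \cite{KP}. We do not describe the solution near the singular point at all. Following Calder\'on \cite{Cal}, we split $U-Q$ into a subcritical part and a finite energy part, and we control the latter only by the energy inequality. The key observation is that the renormalized flow is nevertheless differentiable at $Q$ in $L^2+L^p$, with finitely many unstable directions. Brouwer's theorem then applies.

\subsection{Organization and notation}

Section \ref{sec:ansatz} derives the ODE system and Section \ref{sec:limit} solves its limit. Theorem \ref{thm-steady} is proved in Section \ref{sec:finite}, and Theorems \ref{thm-criterion} and \ref{thm-blowup} in Section \ref{sec:blowup}, which can be read independently.

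\begin{itemize}
\item $\ip{\cdot,\cdot}$ is the inner product of $L^2(\R^n)$ and $\norm{\cdot}_p$ is the norm of $L^p(\R^n)$. The subscript $\si$ on a function space means divergence free.
\item For a function on $[0,1]$, $|u|_{j,I}=\sup_I|u^{(j)}|$ and $|u|_j=|u|_{j,[0,1]}$.
\item $h=1/k$, $\e=k/N$ and $\ka=1+\e$.
\end{itemize}

\section{Equivariant steady solutions}\label{sec:ansatz}

Write $x=(X,Z)\in\R^k\times\R^N$, regard $X$ and $Z$ as vectors in $\R^n$, and let
\[
\xi=\frac{|X|^2}{2k},\qquad\ze=\frac{|Z|^2}{2N}.
\]
Fix an integer $\ell\ge2$. Let $\{Y_\al(Z)\}$ be an orthonormal basis of the homogeneous harmonic polynomials of degree $\ell$ on $\R^N$, multiplied by a common constant so that $\sum_\al Y_\al^2=\ze^\ell$. Differentiating this identity gives
\begin{equation}\label{Ysums}
\sum_\al Y_\al\nb Y_\al=\frac{\ell}{2N}\ze^{\ell-1}Z,\qquad
\sum_\al|\nb Y_\al|^2=\frac\ell2\Big(1+\frac{2(\ell-1)}N\Big)\ze^{\ell-1}.
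\end{equation}
We index the columns by $j=(i,\al)$, $1\le i\le k$, so that $K>n$ for large $k$ and $N$. Our ansatz is
\begin{equation}\label{ansatz}
v=aX+bZ,\qquad\pi=kP,\qquad
f_{i\al}=\be Y_\al e_i+hX_i\big(\ga Y_\al X+\ph Y_\al Z+\om\nb Y_\al\big).
\end{equation}
The coefficients are homogeneous functions of $(\xi,\ze)$. The degree is $-1$ for $a,b,P$, it is $-(\ell+1)/2$ for $\be,\om$, and it is $-(\ell+3)/2$ for $\ga,\ph$. Then $v$ and $f_{i\al}$ are $(-1)$-homogeneous in $x$. Each coefficient is determined by its \emph{profile}, the restriction to $(\xi,\ze)=(s,1-s)$, $0\le s\le1$.

Introduce the operators
\begin{gather*}
\De_{i,j}=(1+2ih)\pd_\xi+(1+2j\e h)\pd_\ze+2h\xi\pd_\xi^2+2\e h\ze\pd_\ze^2,\\
V=2\xi a\,\pd_\xi+2\ze b\,\pd_\ze,\qquad
T=(\be+2\xi\ga)\pd_\xi+(2\ze\ph+\e h\ell\om)\pd_\ze .
\end{gather*}
For $g=g(\xi,\ze)$ we have $v\cdot\nb g=Vg$ and $f_{i\al}\cdot\nb g=hX_iY_\al Tg$. If $H$ is a polynomial of bidegree $(i,j)$ in $(X,Z)$, then $\De(gH)=g\De H+H\De_{i,j}g$. The conditions $\div v=\div f_{i\al}=0$ become
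\begin{equation}\label{constraint}
\begin{aligned}
(1+2\e h\ze\pd_\ze)b&=-\e(1+2h\xi\pd_\xi)a,\\
(1+\e h\ell+2\e h\ze\pd_\ze)\ph&=-\e\big[(1+h+2h\xi\pd_\xi)\ga+h\be_\xi+\e h^2\ell\om_\ze\big].
\end{aligned}
\end{equation}

By \eqref{Ysums}, $\sum_jf_j\cdot\nb f_j=(\ze^\ell\be\ga+hR_1)X+(\ze^\ell\be\ph+O(h))Z$, where
\[
R_1=\ze^\ell\big(T\be+2\xi T\ga+\be\ga+4\xi\ga^2\big)+(\be+2\xi\ga)\Big(\ell\ze^\ell\ph+\om\sum_\al|\nb Y_\al|^2\Big).
\]
Here $O(h^i)$ stands for $h^i$ times a polynomial in $h,\xi,\ze$, the coefficients and their derivatives, with $\e$ and $\ell$ fixed. For the pressure we use
\[
\tr(\nb v)^2=ka^2+Nb^2+4\xi aa_\xi+4\ze bb_\ze+4(\xi a_\xi)^2+4(\ze b_\ze)^2+8\xi\ze a_\ze b_\xi
\]
and
\[
\sum_j\tr(\nb f_j)^2=\div\sum_jf_j\cdot\nb f_j-\sum_jf_j\cdot\nb\div f_j .
\]
For arbitrary coefficients, both terms on the right of the last identity equal $k\ze^\ell\be(\ga+\ph/\e)+O(1)$. Hence
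\[
R_2:=\tr(\nb v)^2-ka^2-Nb^2-\sum_j\tr(\nb f_j)^2=O(1).
\]
Both $R_1$ and $R_2$ are quadratic forms in the coefficients and their first derivatives. In $R_2$, derivatives of $b$ occur only as $\xi b_\xi$ and $\ze b_\ze$. Derivatives of $\ph$ occur only in sums of the form $\sum_{i,\al}hX_iY_\al\,\tilde f_{i\al}\cdot\nb\ph$, with $\tilde f_{i\al}$ as in \eqref{ansatz}, and so carry a factor $\xi\ze^\ell$. In terms of profiles, $b'$ and $\ph'$ therefore always come with a factor $s(1-s)$.

\begin{lem}\label{lem-reduction}
Suppose that $C^3$ profiles satisfy \eqref{constraint} and
\begin{equation}\label{ODEh}
\begin{aligned}
(V-\De_{1,0})a&=\ze^\ell\be\ga-a^2-P_\xi+hR_1,\\
-\De_{0,0}P&=a^2+b^2/\e+hR_2,\\
(V-\mu\De_{0,\ell})\be&=(a-\ell b)\be+2\mu h\ga,\\
(V-\mu\De_{2,\ell})\ga&=Ta-(a+\ell b)\ga,\\
(V-\mu\De_{1,\ell-1})\om&=2\mu\ph-(a+(\ell-2)b)\om .
\end{aligned}
\end{equation}
Then \eqref{ansatz} is a smooth steady solution of \eqref{veNSD} on $\R^n\setminus\{0\}$.
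\end{lem}

\begin{proof}
The first equation is the $X$-component of the momentum equation, and the second is its divergence. The residual of the momentum equation is therefore a divergence-free field $gZ$. Thus $(N+2\ze\pd_\ze)g=0$, and $g=0$ because $g$ is bounded as $\ze\to0$.

The last three equations are the coefficients of $Y_\al e_i$, $hX_iY_\al X$ and $hX_i\nb Y_\al$ in the equation for $f_{i\al}$. The residual of that equation is a field $gX_iY_\al Z$, and it is divergence free because $v$ and $f_{i\al}$ are. So $(N+\ell+2\ze\pd_\ze)g=0$, and again $g=0$. Smoothness follows from elliptic regularity.
\end{proof}

\section{The limit of infinite dimension}\label{sec:limit}

Set $h=0$, so that $b=-\e a$ and $\ph=-\e\ga$. Let $\si=\ze^\ell\be\ga$ and $m=\ze^\ell\be^2$, which are homogeneous of degrees $-2$ and $-1$. In this section we mostly restrict to $(\xi,\ze)=(q,1)$, where $q=s/(1-s)$. Then \eqref{ODEh} gives
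\begin{equation}\label{ODE0}
\begin{aligned}
w_v\,a'&=\si-a-(1+2\e)a^2-P',\\
((1-q)P)'&=-\ka a^2,\\
w_f\,\si'&=ma'+(2\ka qa'-g)\si,\\
w_f\,m'&=\big(2(1-\e)a-\mu(\ell+1)\big)m,
\end{aligned}
\end{equation}
where
\[
w_v=2\ka qa-(1-q),\qquad w_f=2\ka qa-\mu(1-q),\qquad g=2\e a+\mu(\ell+2).
\]
The equation for $\om$ decouples. In the variable $s$, the coefficients of the leading derivatives are the three \emph{speeds} $(1-s)w_v$, $(1-s)w_f$ and $2s-1$. They do not vanish at $s=0$ or $s=1$.

To pass to $h>0$ we need a family of solutions with small forcing terms.

\begin{prop}\label{prop-limit}
There is a rational $\e\in(0,1)$ such that the following holds for all large $\ell$. There are a closed disc $D\subset\R^2$, functions $\chi_1,\chi_2\in C_c^\infty(0,1)$, and a family, continuous on $D$, of numbers $0<\mu\le C\ell^{-2}$, vectors $\tau\in\R^2$ and profiles in $C^\infty[0,1]$ with $\be>0$. The profiles solve \eqref{constraint} and \eqref{ODEh} with $h=0$, with $\tau_1\chi_1$ added to the equation for $a$ and $\tau_2\chi_2$ added to the equation for $P$. Moreover:
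\begin{enumerate}
\item[\rm(i)] Each speed has exactly one zero in $[0,1]$, where its derivative is positive. The zeros satisfy $0<s_f<s_v<s_P=\frac12$.
\item[\rm(ii)] The linearization in the profiles and $\tau$, at fixed $\mu$, has no nonzero $C^1$ solution whose $\be$ and $P$ components vanish at $s_f$.
\item[\rm(iii)] $\tau\ne0$ on $\pd D$, and $\deg(\tau,D,0)\ne0$.
\end{enumerate}
\end{prop}

We cross the sonic points by the strong unstable manifold theorem (see, e.g., \cite{CFL}), in the following form.
\begin{quote}
$(*)$ Consider an analytic system $w(y,u)u'=G(y,u)$ and an equilibrium of $\dot y=w$, $\dot u=G$. Suppose that the eigenvalues are real, that the largest one is positive and simple, and that its eigenvector is transversal to $\{y=\text{const}\}$. Then the corresponding invariant curve is the graph of an analytic solution. It depends analytically on the equilibrium and on parameters. The linearization along it has a regular singular point, whose exponents are the other eigenvalues divided by the largest.
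\end{quote}

\begin{proof}[Proof of Proposition \ref{prop-limit}]
For a shooting parameter $\de>0$ put
\[
q=\de y,\qquad(a,m)=\de^{-1}(A,M),\qquad(P,\si)=\de^{-2}(\Pi,S).
\]
Then $w_v=2\ka yA-1+\de y$, $w_f=2\ka yA-\mu(1-\de y)$, and \eqref{ODE0} becomes
\begin{equation}\label{scaled}
\begin{aligned}
w_vA'&=S-\de A-(1+2\e)A^2-\frac{\Pi-\ka A^2}{1-\de y},\qquad
\Pi'=\de\,\frac{\Pi-\ka A^2}{1-\de y},\\
w_fS'&=MA'+\big(2\ka yA'-2\e A-\de\mu(\ell+2)\big)S,\\
w_fM'&=\big(2(1-\e)A-\de\mu(\ell+1)\big)M .
\end{aligned}
\end{equation}

\emph{Step 1. A model equation.} Set the four parameters $\e,\de,\mu,\de\mu\ell$ equal to zero. Then $M=0$, $S=A$, $\Pi=p$ is a solution if
\begin{equation}\label{model}
(2yA-1)A'=A-p .
\end{equation}
Let $0<p<\frac12$. With $u=A-p$ as the independent variable, \eqref{model} is the linear equation $uy_u=2(p+u)y-1$. Its solution which is analytic at $u=0$ is
\[
y=e^{2u}\sum_{j\ge0}\frac{(-2u)^j}{j!\,(2p-j)},\qquad\text{and}\qquad
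y\big|_{A=0}=e^{-2p}\bigg[\frac1{2p}-\sum_{j\ge1}\frac{(2p)^j}{j!\,(j-2p)}\bigg].
\]
The bracket has negative derivative and runs from $+\infty$ to $-\infty$ on $(0,\frac12)$. It has a simple zero $p_0$.

Take $p=p_0$. We have $y_u(0)>0$ and $uy_{uu}=(2p-1+2u)y_u+2y$. Moving away from $u=0$ in either direction while $y>0$, a first zero of $y_u$ would have $uy_{uu}\le0$, which contradicts this identity. At a zero of $y$ with $u<0$ we have $y_u=-1/u>0$, so $u=-p_0$ is the only such zero. Also $y\to\infty$ as $u\to\infty$. Thus \eqref{model} has an analytic solution on $[0,\infty)$ with
\[
A(0)=0,\qquad A'>0,\qquad A(\infty)=\infty .
\]
We call it the model solution. Along it, $w_v=uy_u$ vanishes only at $y_0=1/(2p_0)>1$.

\smallskip
\emph{Step 2. The sonic point of $v$.} Multiply \eqref{scaled}, solved for the derivatives, by $w_v$. Near the sonic point of the model solution, and for small values of the four parameters, the equilibria form a three-dimensional manifold. The nonzero eigenvalues are close to $1$ and $2p_0<1$, and the model solution follows the first. Fix $y_1\in(0,y_0)$. The solutions given by $(*)$ meet the section $\{y=y_1\}$ in an analytic hypersurface $\{E_1=0\}$.

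When the parameters vanish, $\Pi$, $M/y$ and $(S+M/(2y))/A$ are first integrals, and this hypersurface gives $A(y_1)$ as a function of them. Since $p_0$ is a simple zero, the solutions of \eqref{model} with $A(0)=0$ cross $\{E_1=0\}$ transversally at $p=p_0$. Adding a nonnegative bump function supported in $(y_1/2,y_1)$ to the right side of \eqref{model} also changes $E_1$ to first order. All solutions considered below are as close as we wish to the model solution on $[y_1/2,3y_0]$.

Follow a solution with $M=0$ beyond its sonic point $q_v$, as long as $w_v>0$, $P>0$ and $q<1$. We say that it is of \emph{type S} if it ends at some $q<1$ with $w_v=0<P$, and of \emph{type T} if it ends at some $q<1$ with $P=0<w_v$. Type T is an open condition. Type S is open wherever the right side of the first equation of \eqref{ODE0} is nonzero at the end point, as one sees by using $a$ as the independent variable there.

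\smallskip
\emph{Step 3. Both types occur in a reduced problem.} Let $\mu=\de\mu\ell=0$. Then $M=0$ and $S=Ay^{-\e/\ka}$ solve the last two equations of \eqref{scaled}. The \emph{reduced problem} consists of the first two equations, with this $S$ and with $A(0)=0$, $\Pi(0)=p$. The singularity $y^{-\e/\ka}$ is integrable. By Step 2, for small $\de,\e\ge0$ the function $p\mapsto E_1$ has a unique zero near $p_0$, which is simple. We take this value of $p$.

First let $\e=0$. For $q\le\frac12$ we have $(1-q)\Pi\le p<\frac12$, and hence $w_vA'\ge(1-\de)A-2$. The model solution exceeds $3$ at some $y_2>y_0$. For small $\de$ it follows that $A\ge3$ and $w_v>0$ on $\de y_2\le q\le\frac12$. There $\frac d{dq}((1-q)\Pi)\le-9$, so $\Pi$ reaches zero. Fix such a value $\de_0$. Then fix a rational $\e>0$ so small that $\de_0$ is still of type T.

Next let $\de=0$, with this $\e$. The equation is
\[
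(2\ka yA-1)A'=Ay^{-\e/\ka}-\e A^2-p .
\]
The right side is at most $y^{-2\e/\ka}/(4\e)-p$, which is less than $-p/2$ for large $y$. If $w_v$ stayed positive, we would get $(A^2)'\le-p/(2\ka y)$ for large $y$, which is impossible. So $w_v$ returns to zero at some $y>2y_0$. There $A=1/(2\ka y)<p$, and the right side is negative. Hence some small $\de_1\in(0,\de_0)$ is of type S.

\smallskip
\emph{Step 4. The sonic point of ${\bf f}$.} From now on $\de\in[\de_1,\de_0]$, $p$ is near $p_0$, and $\ell$ is large. The conditions $w_f=0$ and $2(1-\e)a=\mu(\ell+1)$ hold simultaneously at
\[
q_f=\frac{1-\e}{\ka(\ell+1)+1-\e},\qquad\text{provided that}\qquad\mu=\frac{2\ka q_fa(q_f)}{1-q_f}.
\]
We define $\mu$ by this formula, and put $\rho=q_f/\de=O(\ell^{-1})$. For a parameter $\vartheta$ near $1$, prescribe at $y=\rho$
\begin{equation}\label{ringdata}
\Pi=p,\qquad S=p\,((1+\ka)\rho)^{1/\ka},\qquad2\ka qa'=\vartheta g,\qquad ma'=(1-\vartheta)g\si .
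\end{equation}
Here $a'$ is computed from the first equation of \eqref{ODE0}, so that $A'(\rho)=p+o(1)$ as $\ell\to\infty$ when $A(\rho)=O(\rho)$. By the implicit function theorem, the third condition determines $A(\rho)=(\ka p/\vartheta+o(1))\rho$. In particular $\mu=O(\ell^{-2})$.

With these data the right sides of the last two equations of \eqref{ODE0} vanish. Thus we have an equilibrium of the system multiplied by $w_f$. In the original variables its nonzero eigenvalues are $w_f'>0$ and
\begin{equation}\label{negative}
\frac{m+2\ka q\si}{w_v}+(\vartheta-1)g,
\end{equation}
which is negative for $\vartheta\le1$. So $(*)$ gives an analytic solution through $q_f$.

Until Step 7 we take $\vartheta=1$. Then $m=0$ and $\si>0$. We claim that this solution converges on $(0,y_1]$ to that of the reduced problem as $\ell\to\infty$. Put $y=\rho\eta$, $A=\rho\hat A$ and $S=\rho^{1/\ka}\hat S$. In these variables the system has a regular limit, in which
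\[
\hat A=p(\eta+\e),\qquad\rho^{-2}w_f=2\ka p(\eta-1)(\eta+\ka),\qquad\rho^{-2}w_f\,\hat S_\eta=2p(\eta-1)\hat S .
\]
Thus $\hat S\to p(\eta+\ka)^{1/\ka}$ on $0\le\eta\le R$, for each $R$. At $y=R\rho$ this gives $Sy^{\e/\ka}/A=1+O(R^{-1})+o(1)$. For $R\rho\le y\le y_1$, as long as $A$ is comparable to $y$ and $A'$ is bounded,
\[
\frac d{dy}\log\frac{Sy^{\e/\ka}}A
=\frac{\mu(1-\de y)\big(A'/A-\e/(\ka y)\big)-\de\mu(\ell+2)}{w_f}=O\Big(\frac\rho{y^2}\Big).
\]
By a continuity argument, $Sy^{\e/\ka}/A=1+O(R^{-1})+o(1)$ on this whole interval. Letting $R\to\infty$ proves the claim. It also shows that $w_f$ has no other zero in $[0,y_1]$.

The convergence is uniform in $\de$ and in complex $p$ near $p_0$. By Hurwitz's theorem, $p\mapsto E_1$ has a unique, simple zero $p(\de)$ near $p_0$, which is real and analytic in $\de$. Fix a large $\ell$. The solution with $p=p(\de)$ is then of type S for $\de=\de_1$ and of type T for $\de=\de_0$.

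\smallskip
\emph{Step 5. Shooting to the sonic point of $P$.} Let
\[
\cE=\ka qa^2+(q-1)a+P+\tfrac\e\ka(q-1)P .
\]
For $m=0$, the system \eqref{ODE0} implies
\begin{equation}\label{identities}
\cE'=\si>0,\qquad
\Big(\log\frac\si{w_f}\Big)'=-\frac{2(1+2\e)a+\mu(\ell+3)}{w_f}.
\end{equation}
Let $(q_v,q_+)\subset(q_v,1)$ be the maximal interval on which $w_v>0$ and $P>0$. On it $a>0$ and $0<w_f\le2\ka qa$, so $q\si/w_f$ decreases. In particular $\si\le Ca\le C(1+\cE^{1/2})$. Hence $\cE$, $a$, $P$ and $\si$ are bounded. If $q_+<1$, they have limits at $q_+$, since $a$ is the larger root of the quadratic equation defining $\cE$.

Suppose that $q_+<1$ and $w_v(q_+)=0$. At $q_+$ we then have $(1-q)a=2\ka qa^2$, and so $P\ge\ka qa^2+\cE(0)>0$. Inserting this into $P'=(P-\ka a^2)/(1-q)$, we find
\[
\si-a-(1+2\e)a^2-P'\le\si(q_+)-\cE(0).
\]
At both $q_v$ and $q_+$ we have $w_f=(1-\mu)(1-q)$. Also $q_+\ge2q_v$, by closeness to the model solution. Hence $\si(q_+)\le\frac12\si(q_v)$. Both $\de^2\si(q_v)$ and $\de^2\cE(0)$ are close to $p_0$, so the right side above is negative. Consequently both types are open conditions on $\de$. The remaining values of $\de$ form a nonempty compact set $\mathcal G\subset(\de_1,\de_0)$, on which $q_+=1$.

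Let $\de\in\mathcal G$. Then $\ka a^2+P\to\cE(1)>0$ as $q\to1$. Since $((1-q)^2P)'=-(1-q)(\ka a^2+P)$ and $P$ is bounded, both $P$ and $\ka a^2$ tend to $\cE(1)/2$. In particular $w_v(1)=w_f(1)>0$. The system multiplied by $q-1$ has the manifold of equilibria $\{q=1,\ P=\ka a^2\}$, with nonzero eigenvalues $1$ and $-2$. Our solution lies on its unstable manifold, and so it is analytic across $q=1$ by $(*)$. In a section $\{q=q_2\}$ with $q_2<1$ close to $1$, the unstable manifold is an analytic hypersurface $\{E_2=0\}$.

A nearby solution with $E_2\ne0$ leaves the unstable manifold as $q$ increases. Very near $q=1$, the difference $P-\ka a^2$ then attains a fixed small size, with a sign determined by that of $E_2$. From then on $P'=(P-\ka a^2)/(1-q)$ dominates the first equation of \eqref{ODE0}, so $P$ and $a$ are monotone in opposite directions. The solution is of type S if $P$ increases, and of type T if $P$ decreases.

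Thus $\mathcal G$ is locally the zero set of the analytic function $\de\mapsto E_2$. Its set of accumulation points is open and closed, hence empty. So $\mathcal G$ is finite. Some $\de_*\in\mathcal G$ separates the two types, and $E_2$ changes sign at $\de_*$.

\smallskip
\emph{Step 6. The range $q>1$.} Let $\de=\de_*$. For $q>1$, $P$ is the mean of $\ka a^2$ over $[1,q]$, so it is positive. At a first zero of $a$ we would have $w_va'=\si+P/(q-1)>0$, which is impossible. So $a$, $w_v$ and $w_f$ stay positive.

Since $w_f\le q(2\ka a+\mu)$, \eqref{identities} gives $\si\le Cq^{-\e/\ka}(1+a)$. For $q\ge2$ we have $a+P\le C\cE/q$. It follows that the solution is global, that $\cE=O(q^{1-\e/\ka})$, and that $a\to0$. Using \eqref{identities} again, $\si=O(q^{-\ell-1})$. Hence $\cE$, $qa$, $qP$ and $q^2\si$ are bounded.

This means that the profiles of $a$, $P$ and $\si$ are bounded near $s=1$, where the speeds do not vanish. By the equations, the derivatives of the profiles of $a$ and $P$ are bounded too. The profile of $\si/\ze^\ell=\be\ga$ solves a linear equation with bounded coefficients, and so it is bounded. The system for $a$, $P$, $\be\ga$ and $\be^2$ is regular at $s=1$. Therefore the solution extends smoothly to $s=1$, and so do all nearby solutions.

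\smallskip
\emph{Step 7. The family.} Let $\chi_1$ be the bump function of Step 2, and let $\chi_2$ be a narrow bump function just before $q_2$. The forcing $\tau_2\chi_2$ moves the solution nearly along the eigenvector for the eigenvalue $-2$, so $\pd E_2/\pd\tau_2\ne0$. For $(\de,p,\vartheta)$ near $(\de_*,p(\de_*),1)$, start from \eqref{ringdata}, choose $\tau_1$ so that $E_1=0$, and then choose $\tau_2$ so that $E_2=0$. This gives a solution on $[0,1]$ which satisfies (i).

For $\vartheta=1$, $\tau_1$ vanishes exactly on the curve $p=p(\de)$, where $\pd_p\tau_1\ne0$. Along this curve $\tau_2$ has an isolated zero at $\de_*$ and changes sign there. So (iii) holds on a small disc $D$ around $(\de_*,p(\de_*))$, and it persists for a fixed $\vartheta<1$ close to $1$. For this $\vartheta$ the profile of $m/\ze^\ell$ is positive, and we recover $\be>0$ and $\ga$. The linear equation for $\om$ has the negative exponent $-2\ka a/w_f'$ at $q_f$. It has a unique bounded solution, which is smooth.

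It remains to prove (ii). Denote a linearized solution by dots, with $\dot m=\dot P=0$ at $q_f$. There $m'/m=2(1-\e)a'/w_f'$, so the linearized equation for $m$ gives $(w_f'-2\ka qa')\dot a=0$. As $w_f'-2\ka qa'=2\ka a+\mu>0$, we get $\dot a(q_f)=0$. The linearized equation for $\si$ then says that $\dot\si(q_f)$ times \eqref{negative} is zero. So the linearized solution vanishes at $q_f$. No exponent at $q_f$ is positive, and hence it vanishes near $q_f$.

At $q_v$ the exponents are $0,0,0$ and a number in $(0,1)$. At $q=1$ they are $0,0,0,-2$. At both points, therefore, the $C^1$ solutions form a three-dimensional space, which consists of the variations tangent to $\{E_1=0\}$ and to $\{E_2=0\}$ respectively. This gives, in turn, $\dot\tau_1=0$, the vanishing of the solution across $q_v$, $\dot\tau_2=0$, and its vanishing everywhere. Finally $\dot\om=0$.
\end{proof}

\section{Steady solutions in finite dimensions}\label{sec:finite}

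Fix $\e$, $\ell$ and the family of Proposition \ref{prop-limit}. In this section all functions are profiles. Up to terms of order zero, the left side of each equation in \eqref{ODEh} has the form
\[
Lu=-hcu''+wu',
\]
where $c$ is a positive multiple of $s(1-s)(1-s+\e s)$. Near our family, $w$ is a small perturbation of the corresponding speed. We use the space
\[
\mathcal D^r=\{u\in C^{r+1}[0,1]:\ cu''\in C^r[0,1]\}.
\]
Below, the constants $C$ do not depend on the order of differentiation, and $h$ is small depending on that order.

\begin{lem}\label{lem-scalar}
Let $s_0$ be the zero of $w$, and let $I\Subset I'$ be relatively open intervals in $[0,1]$. Then
\begin{align}
|u|_{j+1,I}+h|cu^{(j+2)}|_{0,I}&\le C|Lu|_{j,I'}+C_j\norm u_{C^j(I')}&&\text{if }s_0\notin\overline{I'},\label{away}\\
|u|_{j,I}&\le\frac Cj|Lu|_{j,I'}+C_j\norm{(u,Lu)}_{C^{j-1}(I')}&&\text{if }s_0\in I,\ I'\text{ is small},\ j\ge1,\label{near}\\
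h|u|_{j+1}&\le C|u|_j+Ch|Lu|_j+C_jh\norm u_{C^j}.\label{interp}
\end{align}
Moreover, $L+1:\mathcal D^r\to C^r$ is invertible, and $h\norm u_{C^{r+1}}\le C_r\norm{(L+1)u}_{C^r}$.
\end{lem}

\begin{proof}
For \eqref{away}, $y=u^{(j+1)}$ satisfies
\[
-hcy'+(w-jhc')y=(Lu)^{(j)}+O(C_j\norm u_{C^j(I')}).
\]
Suppose that $w>0$; the other case is symmetric. Let $s_1=1$ if $1\in I'$. Otherwise use the mean value theorem to choose $s_1\in I'$, to the right of $I$, with $|y(s_1)|\le C|u|_{j,I'}$. Consider the maximum of $|y|$ on $[\inf I,s_1]$. Unless it is attained at $s_1<1$, we have $cyy'\le0$ there, and the equation bounds $|y|$. It then also bounds $hcy'$.

For \eqref{near}, $y=u^{(j)}$ satisfies
\[
-hcy''+(w-jhc')y'+(jw'+O(j^2h))y=(Lu)^{(j)}+O(C_j\norm u_{C^{j-1}(I')}).
\]
Since $w'>0$ near $s_0$, the maximum principle applies. The boundary values are bounded by \eqref{away}.

Away from $s_0$, \eqref{interp} follows from \eqref{away}. Near $s_0$, use $h\sup|y'|\le2\sup|y|+h^2\sup|y''|$ on intervals of length $h$, and express $hy''$ from the last equation. The term containing $y'$ is absorbed, because $w/c$ is small.

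The operator $L+1$ has regular singular points at $s=0$ and $s=1$, each with exponents $0$ and a large negative number. It is injective by the maximum principle, and so it is invertible by variation of constants. The last bound follows from the maximum principle and \eqref{away}--\eqref{interp}.
\end{proof}

We write $F=(\be,\ga,\om)$ and $y=(b,\ph)$. The operators on the left of \eqref{constraint} are $1+O(h)-2\e hs(1-s)\pd_s$. Their kernels are unbounded at $s=1$. Integrating from $s=1$, we see that \eqref{constraint} determines $y$ linearly from $(a,F)$, with
\[
\norm y_{C^r}+h\norm{cy'}_{C^r}\le C_r\norm{(a,F)}_{C^r}+C_rh\norm{(a,F)}_{C^{r+1}}.
\]
We always regard $y$ as eliminated in this way. Estimate \eqref{away} also applies to \eqref{constraint}, with $y=u'$ and $w=1+O(h)$.

For a point of $D$, keep $\mu$ fixed. The \emph{augmented problem} is \eqref{ODEh} with the forcing terms $\tau_1\chi_1$ and $\tau_2\chi_2$, together with the condition that $\be(s_f)$ and $P(s_f)$ keep their values from Proposition \ref{prop-limit}. Its unknowns are $(a,F,P,\tau)$.

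\begin{lem}\label{lem-linear}
Let $r$ be large. Let $\mathcal L_h$ be the linearization of the augmented problem at profiles which are $O(h)$-close in $C^{r+6}$ to those of Proposition \ref{prop-limit}. For small $h$, uniformly on $D$, the map $\mathcal L_h:(\mathcal D^r)^5\times\R^2\to(C^r)^5\times\R^2$ is invertible, and
\begin{equation}\label{inverse}
\norm{\mathcal L_h^{-1}g}_{C^r}\le C_r\norm g_{C^{r+1}},\qquad
\norm{\mathcal L_h^{-1}g}_{\mathcal D^r}\le C_rh^{-3}\norm g_{C^r},
\end{equation}
where the norms include the $\R^2$ components.
\end{lem}

\begin{proof}
We use the same letters for the linearized unknowns. By Section \ref{sec:ansatz}, the equations have the form
\begin{equation}\label{structure}
\begin{aligned}
L_va&=[a,F,y,P,P',\tau]+h[F']+g_a,\\
L_fF&=[a,F,y,a']+g_F,\\
L_PP&=[a,F,y,P,\tau]+h[a',F',cy']+g_P,
\end{aligned}
\end{equation}
where $[\cdots]$ denotes a linear expression whose coefficients are bounded in $C^{r+2}$. Suppose first that $g\in C^r$ and $g_P\in C^{r+1}$. Let $J$ be the complement of a small neighborhood of $s_v$, and put
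\begin{align*}
N_0&=\norm{(a,F,y)}_{C^{r-1}}+\norm P_{C^r}+|\tau|+\norm g_{C^r}+\norm{g_P}_{C^{r+1}},\\
N_1&=|y|_r+h|cy'|_r+h|a|_{r+1}+h|F|_{r+1},\\
N_2&=|a|_r+|F|_r+|P|_{r+1}+|a|_{r+1,J}+N_1 .
\end{align*}
Write $A_1\preceq A_2$ if $A_1\le CA_2+C_rN_0+o(1)N_2$ as $h\to0$. A term which is $\preceq0$ may be multiplied by any constant $C_r$.

By \eqref{interp} and \eqref{constraint},
\begin{equation}\label{e1}
N_1\preceq|a|_r+|F|_r .
\end{equation}
By \eqref{away} with $j=r-1$, we have $|a|_{r,I}\preceq0$ on intervals away from $s_v$, and $|F|_{r,I}\preceq|a|_{r,I'}$ on intervals away from $s_f$. Combining these bounds with \eqref{near} for $j=r$, at $s_v$ and at $s_f\in J$, we get
\begin{equation}\label{e2}
|a|_r\preceq r^{-1}N_2,\qquad|F|_r\preceq|a|_r+r^{-1}N_2 .
\end{equation}
By \eqref{away} with $j=r$,
\begin{equation}\label{e3}
|a|_{r+1,J}\preceq|a|_r+|F|_r+|P|_{r+1}+N_1 .
\end{equation}
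The point $s_P$ differs from $s_v$ and $s_f$. We can therefore apply \eqref{away} to $a$, $F$ and $y$ in turn, on nested neighborhoods of $s_P$. On the smallest one, $I$, we find $|(a,F,y)|_{r,I}\preceq0$ and
\[
|(a,F,y)|_{r+1,I}+h|(a,F,y)|_{r+2,I}\preceq N_2 .
\]
Hence $|L_PP|_{r+1,I}\preceq N_2$ and $\norm{L_PP}_{C^r(I)}\preceq0$. Using \eqref{near} with $j=r+1$ at $s_P$, and \eqref{away} with $j=r$ elsewhere, we obtain
\begin{equation}\label{e4}
|P|_{r+1}\preceq|a|_r+|F|_r+N_1+r^{-1}N_2 .
\end{equation}
Together, \eqref{e1}--\eqref{e4} give $N_2\preceq r^{-1}N_2$. For $r$ large and then $h$ small, this means that
\begin{equation}\label{garding}
N_2\le C_rN_0 .
\end{equation}

We next remove the unknowns from $N_0$. If this were impossible, there would be a sequence with $h\to0$, $N_0=1$ and data tending to zero. By \eqref{garding} and the compactness of $D$, a subsequence would converge to a nonzero $C^{r-1}$ solution of the linearized limit problem. This contradicts Proposition \ref{prop-limit}(ii). So $\mathcal L_h$ is injective, and the first bound in \eqref{inverse} holds.

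If $g_P$ is only in $C^r$, subtract $(L_P+1)^{-1}g_P$ from $P$. By Lemma \ref{lem-scalar}, this reduces to the previous case at the cost of a factor $h^{-1}$. Estimate \eqref{interp} and the equations then bound the $\mathcal D^r$ norm, at the cost of a further factor $h^{-2}$.

Finally, \eqref{garding} remains true if the brackets in \eqref{structure} are multiplied by a number in $[0,1]$. For fixed $h$, the resulting operators therefore have closed range and finite-dimensional kernel, and their index is constant. When the brackets are absent, the index is zero by Lemma \ref{lem-scalar}. Hence $\mathcal L_h$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-steady}]
Choose $\ell$ so large that $\mu<\min(\mu_0,1)$ on $D$, and fix a large $r$. The profiles of Proposition \ref{prop-limit} solve the augmented problem up to an error $O(h)$ in $C^{r+40}$. Correct the error seven times, using the inverse of the linearization at these profiles. By the first bound in \eqref{inverse}, each correction gains a factor $h$ and loses at most three derivatives. We obtain profiles which are $O(h)$-close to the original ones in $C^{r+6}$, with error $O(h^8)$ in $C^r$.

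The nonlinear terms are quadratic, with norm $O(h^{-1})$ from $\mathcal D^r$ to $C^r$. By the second bound in \eqref{inverse}, the contraction mapping theorem gives an exact solution of the augmented problem within distance $O(h^5)$. It depends continuously on the point of $D$, and its $\tau$ differs by $O(h)$ from that of Proposition \ref{prop-limit}. By (iii), $\tau$ vanishes at some point of $D$.

Take $h=1/k$, with $k$ large and $N=k/\e$ an integer. Lemma \ref{lem-reduction} gives a steady solution $Q=(v,f_j)$, which is nonzero because $\be>0$.

The profiles are bounded in $C^1$, and $\mu$ is bounded below, uniformly in $k$. Also $\xi+\ze$ is comparable to $|x|^2/n$. From \eqref{ansatz} and \eqref{Ysums},
\[
|\nb v|_{\rm op}\le\frac C{\xi+\ze}\le\frac{Cn}{|x|^2},\qquad
\sum_j|\nb f_j|^2\le\frac{Ck}{(\xi+\ze)^2}\le\frac{Cn^3}{|x|^4}.
\]
The factor $k$ comes from the terms $\be e_i\otimes\nb Y_\al$. By the Cauchy--Schwarz and Hardy inequalities,
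\[
|\ip{B(W,Q),W}|\le Cn^{3/2}\int\frac{|W|^2}{|x|^2}\,dx\le\frac{4Cn^{3/2}}{(n-2)^2}\norm{\nb W}_2^2 .
\]
This gives \eqref{stable} when $k$ is large.
\end{proof}

\section{Finite time blowup}\label{sec:blowup}

Let $Q$ be as in Theorem \ref{thm-criterion}. Fix $n<p<\infty$, and let
\[
\cX=L^2_\si(\R^n)+L^p_\si(\R^n).
\]
Each vector field in $Q$ has zero flux through spheres, by homogeneity. A cutoff and a Bogovski\u\i\ correction therefore give $Q=Q_0+Q_1$, with both parts divergence free, $Q_0$ supported in the ball $B_2$, and $Q_1$ smooth. Since $n\ge5$, we have $Q_0\in H^1\cap L^{2p/(p-2)}$, and $Q_1\in L^p\cap L^\infty$. In particular $Q\in\cX$, and
\begin{equation}\label{Q0G}
\norm{\,|Q_0|\,|G|\,}_2\le C\norm G_{L^p(B_2)} .
\end{equation}
Recall that $B(U,U')$ is the divergence of a bilinear expression in $U$ and $U'$.

\subsection{The linearized flow}

Let $S(t)$ be the solution operator of
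\begin{equation}\label{linear}
\pd_tW-\sA\De W+\PP\big(B(Q,W)+B(W,Q)\big)=0 .
\end{equation}
By Hardy's inequality and \eqref{stable}, the associated form is bounded and coercive on $\dot H^1_\si$. So $S(t)$ is an analytic contraction semigroup on $L^2_\si$, with $\norm{\nb S(t)}_{L^2\to L^2}\le Ct^{-1/2}$, and solutions of \eqref{linear} in $L^\infty L^2\cap L^2H^1$ are unique.

To extend $S(t)$ to $\cX$, write $W_0=H_0+G_0$ with $H_0\in L^2_\si$ and $G_0\in L^p_\si$. Let $G^{\rm lin}$ be the mild $L^p$ solution, with data $G_0$, of \eqref{linear} with $Q_1$ in place of $Q$. Let $H^{\rm lin}$ be the energy solution of \eqref{linear} with data $H_0$ and right side $-\PP(B(Q_0,G^{\rm lin})+B(G^{\rm lin},Q_0))$, which exists by \eqref{Q0G}. We set $S(t)W_0=G^{\rm lin}(t)+H^{\rm lin}(t)$. By uniqueness in the energy class, this does not depend on the splitting.

For $0<\la<\frac12$ put $\mathcal ZW(x)=\la W(\la x)$, $t_1=1-\la^2$ and $\cM=\mathcal ZS(t_1)$.

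\begin{lem}\label{lem-spectrum}
If $\la$ is small, then there are $\varrho\in(0,1)$ and an $\cM$-invariant splitting $\cX=\cX_u\oplus\cX_s$ with $\dim\cX_u<\infty$, such that the spectrum of $\cM$ lies in $\{|z|>\varrho\}$ on $\cX_u$ and in $\{|z|<\varrho\}$ on $\cX_s$.
\end{lem}

\begin{proof}
Choose $\la$ so that
\[
\norm{\mathcal ZG^{\rm lin}(t_1)}_p\le C\la^{1-n/p}\norm{G_0}_p\le\tfrac14\norm{G_0}_p .
\]
By parabolic regularity, the map $G_0\mapsto G^{\rm lin}$ is compact from $L^p$ to $L^2(0,t_1;L^p(B_2))$. So, by \eqref{Q0G}, the contribution of $G_0$ to $H^{\rm lin}(t_1)$ is a compact map into $L^2$.

The remaining term $\mathcal ZS(t_1)H_0$ is bounded in $H^1$ by $C\norm{H_0}_2$. Its part with frequencies above $R$ has $L^2$ norm at most $CR^{-1}\norm{H_0}_2$, and the rest has $L^p$ norm at most $CR^{n/2}\norm{H_0}_2$. Give $\cX$ the equivalent norm $\inf(\Lambda\norm H_2+\norm G_p)$, the infimum being over all splittings. If we take $R$ large and then $\Lambda$ large, this term has norm at most $\frac14\Lambda\norm{H_0}_2$.

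Thus $\cM$ maps the open unit ball into the sum of a compact set and a ball of radius $\frac14$. The essential spectral radius is bounded by the measure of noncompactness \cite{Nus}. So the spectrum in $\{|z|>\frac14\}$ consists of isolated eigenvalues of finite multiplicity. Choose $\varrho\in(\frac14,1)$ such that the circle $|z|=\varrho$ avoids them.
\end{proof}

\subsection{Differentiability of the nonlinear flow}

The next lemma is uniform over all strong solutions, however large their higher norms may be.

\begin{lem}\label{lem-diff}
For every $\eta>0$ there is $\de>0$ with the following property. If $U$ is a strong solution on $[0,t_1]$ and $W_0=U(0)-Q$ satisfies $\norm{W_0}_\cX\le2\de$, then
\[
\norm{\mathcal ZU(t_1)-Q-\cM W_0}_\cX\le\eta\norm{W_0}_\cX .
\]
\end{lem}

\begin{proof}
Write $W_0=H_0+G_0$ with $\epsilon:=\norm{H_0}_2+\norm{G_0}_p\le C\norm{W_0}_\cX$. For small $\epsilon$, the equation
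\[
\pd_tG-\sA\De G+\PP\big(B(Q_1,G)+B(G,Q_1)+B(G,G)\big)=0,\qquad G(0)=G_0,
\]
has a mild solution on $[0,1]$, by the usual subcritical contraction argument. It satisfies
\[
\norm G_p+t^{n/(2p)}\norm G_\infty\le C\epsilon,\qquad\norm{G-G^{\rm lin}}_p\le C\epsilon^2 .
\]
Let $H=U-Q-G$. The field $Q_1$ is a steady solution with a force in $C_c^\infty$. So $H+Q_0=U-(Q_1+G)$ solves a linear Stokes system with coefficients in $L^2_tL^\infty_x$, with this force, and with data in $L^2$. By uniqueness of mild solutions, $H\in C_tL^2\cap L^2_tH^1$. Its equation is
\begin{equation}\label{Heq}
\pd_tH-\sA\De H+\PP\big(B(U,H)+B(H,Q)+B(H,G)+B(Q_0,G)+B(G,Q_0)\big)=0 .
\end{equation}
Since $U$ is bounded, we may test with $H$, and $\ip{B(U,H),H}=0$. By \eqref{stable} and \eqref{Q0G},
\begin{equation}\label{energy}
\frac d{dt}\norm H_2^2+c\norm{\nb H}_2^2\le C\norm G_\infty^2\norm H_2^2+C\epsilon^2 .
\end{equation}
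Hence $H$ and $H^{\rm lin}$ are $O(\epsilon)$ in $L^\infty L^2\cap L^2H^1$. As $\mathcal ZQ=Q$, it suffices to show that $\Phi=(H-H^{\rm lin})/\epsilon$ satisfies $\norm{\Phi(t_1)}_\cX\to0$ as $\epsilon\to0$, uniformly in $U$. Let $P_{\le R}$ and $P_{>R}$ be the sharp Fourier cutoffs.

\smallskip
\emph{Low frequencies.} Fix $R$. The function $\Phi$ solves \eqref{linear} with zero data. Its right side is the projected divergence of a term which is $O(\epsilon)$ in $L^2L^2+L^\infty L^1$. Take any sequence of solutions with $\epsilon_i\to0$, and any points $x_i$. A subsequence of $\Phi_i(\cdot+x_i)$ converges weakly in $L^2H^1$, and weakly in $L^2$ at every time. The limit is an energy solution of \eqref{linear} with zero data, with $Q$ replaced by a translate of $Q$ or by zero. So the limit vanishes, and $P_{\le R}\Phi_i(x_i,t_1)\to0$. Thus $P_{\le R}\Phi(t_1)\to0$ in $L^\infty$. It is bounded in $L^2$, and so it tends to zero in $L^p$.

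\smallskip
\emph{High frequencies.} Let $0<\al<\frac14$. We have $\int_0^{t_1}\norm{\nb H}_2^2\,dt\le C\epsilon^2$, while $\int_0^\al d\theta/\theta=\infty$. So there is $\theta\in[\theta_\al,\al]$, with $\theta_\al>0$ depending only on $\al$, such that
\[
\theta\norm{\nb H(t_1-\theta)}_2^2\le\al^4\epsilon^2 .
\]
Put $R=\al\theta^{-1/2}$, which is bounded in terms of $\al$. Then $\norm{P_{>R}H(t_1-\theta)}_2\le\al\epsilon$. Insert $U=Q+G+H$ into \eqref{Heq}. By Hardy's inequality, $\pd_tH$ is the projected divergence of a term which is $O(\epsilon)$ in $L^2L^2$ plus a term which is $O(\epsilon^2)$ in $L^\infty L^1$. Therefore
\[
\norm{P_{\le R}\big(H(t_1)-H(t_1-\theta)\big)}_2\le CR\theta^{1/2}\epsilon+CR^{1+n/2}\epsilon^2\le C\al\epsilon+C_\al\epsilon^2 .
\]
On the other hand, \eqref{energy} gives $\norm{H(t_1)}_2^2\le\norm{H(t_1-\theta)}_2^2+C\al\epsilon^2$. Subtracting the low frequency energy from the total energy, we find
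\[
\norm{P_{>R}H(t_1)}_2^2\le C\al\epsilon^2+C_\al\epsilon^3 .
\]
This bound persists if $R$ is increased, and the same argument applies to $H^{\rm lin}$. Together with the low frequency bound, this gives $\limsup_{\epsilon\to0}\norm{\Phi(t_1)}_\cX\le C\al^{1/2}$. Since $\al$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of the blowup theorems}

\begin{proof}[Proof of Theorem \ref{thm-criterion}]
Suppose that every $U_0\in C^\infty_{c,\si}$ has a strong solution on $[0,1]$. Let $\Pi_u$ and $\Pi_s$ be the projections given by Lemma \ref{lem-spectrum}. Since $C^\infty_{c,\si}$ is dense in $\cX$, there is a linear map $\iota:\cX_u\to C^\infty_{c,\si}$ with $\Pi_u\iota={\rm id}$. Let $\eta$ be small, let $\de$ be given by Lemma \ref{lem-diff}, and choose $\tilde U\in C^\infty_{c,\si}$ with $\|\tilde U-Q\|_\cX\le\eta\de$. Below, $C$ and $C_1$ do not depend on $\eta$ or $\de$.

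For $w\in\cX_u$, let $U$ be the strong solution with data $\tilde U+\iota(w-\Pi_u(\tilde U-Q))$, and put
\[
W_j(w)=\la^jU(\la^j\,\cdot\,,1-\la^{2j})-Q,\qquad j\ge0 .
\]
Each $W_j$ is continuous from $\cX_u$ to $\cX$, and $\Pi_uW_0=w$. Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and equal to $0$ on $[2,\infty)$. Define
\[
r_j(w)=\chi\Big(\frac{\norm{W_j}_\cX}{\de\varrho^j}\Big)\big(W_{j+1}-\cM W_j\big).
\]
By scaling and Lemma \ref{lem-diff}, $\norm{r_j(w)}_\cX\le2\eta\de\varrho^j$ for every $w$. So the map
\[
w\longmapsto-\sum_{i\ge0}\cM^{-i-1}\Pi_ur_i(w)
\]
is continuous from $\cX_u$ into its ball of radius $C_1\eta\de$. By Brouwer's theorem it has a fixed point $w$, and then $\norm{W_0}_\cX\le C\eta\de$.

For this $w$, let $\tilde W_0=W_0$ and $\tilde W_{j+1}=\cM\tilde W_j+r_j$. Then
\[
\tilde W_j=\cM^j\Pi_sW_0+\sum_{i<j}\cM^{j-i-1}\Pi_sr_i-\sum_{i\ge j}\cM^{j-i-1}\Pi_ur_i .
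\]
Hence $\|\tilde W_j\|_\cX\le C\eta\de\varrho^j\le\de\varrho^j$ if $\eta$ is small. By induction, every cutoff equals $1$ and $W_j=\tilde W_j$.

Therefore $\la^jU(\la^j\,\cdot\,,1-\la^{2j})\to Q$ in $L^2_{\rm loc}$. But $U$ is bounded on $\R^n\times[0,1]$, so the same sequence tends to zero. This contradicts $Q\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-blowup}]
Theorems \ref{thm-steady} and \ref{thm-criterion} give a strong solution on $\R^n$, with $K>n$ columns and data in $C_c^\infty$, whose maximal existence time is $T_*\le1$. Suppose that $v$ is bounded on $[0,T_*)$. Each $f_j$ solves a linear heat system whose lower order terms are in divergence form, with bounded coefficients. So $f_j$ is bounded too. The standard estimate
\[
\frac d{dt}\norm U_{H^m}^2\le C\norm U_\infty^2\norm U_{H^m}^2
\]
then continues the solution beyond $T_*$, a contradiction. Hence $v$ is unbounded.

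Let $d=K$. Regard $v$ and the $f_j$ as vector fields on $\R^n\times\TT^{d-n}$ which are independent of the periodic variables and whose last $d-n$ components vanish. This is the required solution of veNSD.
\end{proof}

\end{document}
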